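\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\V}{\mathbb V}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sS}{\mathscr S}
\newcommand{\fs}{\mathfrak s}
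\newcommand{\U}{\mathrm U}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\NT}{\mathrm{NT}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\sing}{\mathrm{ss}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\BC}{BC}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}

\title[CM abelian varieties and central $L$-derivatives]{Chow groups of CM abelian varieties and central derivatives of Hecke $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the nonvanishing predicted by the Beilinson--Bloch conjecture in analytic rank one for the third cohomology of CM abelian varieties. If a conjugate self-dual Hecke character of a CM field occurs in $H^3$ and its $L$-function has a simple central zero, then it carries a cycle of infinite order on the abelian variety itself. In Hodge level three this cycle is nonzero in the Griffiths group. There is no condition on the field or on the ramification. The theorem applies to the cube of every CM elliptic curve over $\Q$, which is Bloch's original example, and to Fermat threefolds.
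\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Bloch \cite{Blo} and Beilinson \cite{Bei} conjectured that a central zero of the $L$-function of $H^{2r-1}$ of a variety is explained by homologically trivial cycles of codimension $r$. Bloch's test case was the cube of a CM elliptic curve with Hecke character $\psi$. There a zero of $L(\psi^3,s)$ at $s=2$ should give a class of infinite order in the Griffiths group, that is, modulo algebraic equivalence. Buhler, Schoen and Top \cite{BST} gave further evidence. Many particular cycles on such threefolds are known to have infinite order (see \cite{SS} for recent results), by arguments which do not start from the $L$-function.

The theorems which do start from a simple zero descend from the formula of Gross and Zagier \cite{GZ}. For points on modular abelian varieties the general case is due to Yuan, Zhang and Zhang \cite{YZZ}. In higher codimension, S.~Zhang \cite{Zh97} and Y.~Liu \cite{Liu26} obtained cycles on Kuga--Sato varieties. Li and Liu \cite{LL1,LL2} obtained cycles on unitary Shimura varieties from the arithmetic inner product formula, and Chi \cite{Chi} relaxed their hypotheses at ramified places.

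These cycles live on modular varieties. Moving them to a given variety with the same $L$-function requires a case of the Tate conjecture, even for Hecke characters \cite{BDP}. Moreover, a correspondence which is an isomorphism on cohomology is not known to preserve the nonvanishing of a height. For triple products of curves, Gross and Kudla \cite{GK} conjectured a formula free of both difficulties. Yuan, Zhang and Zhang \cite{YZZ3} proved it under restrictive ramification hypotheses, and this is the earlier work closest to ours.

In this article we deduce the nonvanishing for $H^3$ of CM abelian varieties from the arithmetic inner product formula for $\U(1,1)$.

\subsection{Main results}

Let $E/F$ be a CM extension with quadratic character $\eta$. The case $F=\Q$ is allowed. We identify $E_u$ with $\C$ for every real place $u$ of $F$.

\begin{definition}
A unitary Hecke character $\chi$ of $E$ is \emph{conjugate symplectic} if $\chi|_{\A_F^\times}=\eta$. Then $\chi_u(z)=(z/|z|)^{k_u(\chi)}$ for an odd integer $k_u(\chi)$. The \emph{Hodge level} of $\chi$ is $\max_u|k_u(\chi)|$.
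\end{definition}

We use contravariant Chow motives over $E$ with complex coefficients, and put $\CH(M)=\Hom(\mathbf 1,M)$. If $M$ is cut out of $h(Y)(r)$ by a projector $p$, then $\CH(M)=p\CH^r(Y)_\C$. We call $M$ a \emph{CM motive} if, over a finite extension of $E$, it is a summand of a sum of Tate twists of motives of CM abelian varieties. We write $M(\chi)$ for a CM motive of rank one whose Galois character corresponds to $\chi|\cdot|^{1/2}$. It has weight $-1$, so the elements of $\CH(M(\chi))$ are homologically trivial.

\begin{theorem}\label{thm:main}
Let $\chi$ be a conjugate symplectic Hecke character of Hodge level at most $3$, with $\ord_{s=1/2}L(s,\chi)=1$.
\begin{enumerate}[(1)]
\item We have $\CH(M(\chi))\neq0$.
\item If the Hodge level is $3$, then $\CH(M(\chi))$ contains a class which is nonzero modulo algebraic equivalence over $\overline\Q$.
\end{enumerate}
\end{theorem}

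The condition on the Hodge level holds for every character in $H^3$. In Hodge level one, part (1) concerns rational points and is a case of the Gross--Zagier--Kolyvagin theorem. The new case is Hodge level three.

\begin{corollary}\label{co:bloch}
Let $C/\Q$ be an elliptic curve with complex multiplication and Hecke character $\psi$. If $L(\psi^3,s)$ has a simple zero at $s=2$, then $C^3$ carries a homologically trivial one-cycle, defined over $\Q$, which has infinite order in the Griffiths group of $C^3_{\overline\Q}$.
\end{corollary}

\begin{corollary}\label{co:fermat}
Let $Y\subset\mathbb P^4$ be the threefold $a_0x_0^m+\dots+a_4x_4^m=0$, with $m\geq3$ and $a_i\in\Q^\times$, and let $E=\Q(\mu_m)$. Write $L(s+\frac32,H^3(Y_E))=\prod_aL(s,\chi_a)$, with one Jacobi sum character for each eigenline of $\mu_m^5$. Then the rank of the group of homologically trivial classes in $\CH^2(Y_E)$ is at least the number of $a$ with $\ord_{s=1/2}L(s,\chi_a)=1$.
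\end{corollary}

\begin{remark}\label{rem:unique}
The motive $M(\chi)$ is unique up to isomorphism, and we use this in the proof. Indeed, Tate classes on CM abelian varieties are combinations of Hodge classes \cite{Poh}, and these are algebraic by \cite{OAI}. An isomorphism of homological motives lifts to Chow motives by finite dimensionality \cite{Kim}. This is our only use of \cite{OAI}. Corollary \ref{co:bloch} does not depend on it, because only powers of one CM elliptic curve occur there, and their Hodge rings are generated by divisors.
\end{remark}

\begin{remark}
We prove no upper bound for $\CH(M(\chi))$. We also do not reach Hodge level five or more. The argument uses that the Chow motive of a curve is determined by its Jacobian (Lemma \ref{lem:motive}), and we know no substitute in higher dimension.
\end{remark}

\subsection{Structure of this paper}

Let $X$ be a unitary Shimura curve. Theta series give maps $f_i,f_i'$ from $X$ to CM abelian varieties $A_i$, for $i=1,2$. We study the N\'eron--Tate intersection number
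\[
\NT=(f_1,\bar f_1')^*\widehat P_1\cdot(f_2,\bar f_2')^*\widehat P_2,
\]
where $\widehat P_i$ is the Poincar\'e bundle. The four maps can be paired in two ways. Pairing $f_i$ with $f_i'$ exhibits $\NT$ as an intersection of two divisors on $X$. Pairing $f_1$ with $f_2$ exhibits it as the height of a curve in $X\times A_1\times A_2$. In the same way, an Eisenstein series on $\U(2,2)$ can be expanded along two different doubling subgroups. We compare the two sides in the first pairing and read off the result in the second. The proof has three parts.

\medskip
\noindent\textbf{(I) A limit formula (Sections \ref{sec:divisors} and \ref{sec:doubling}).} The divisors above are CM values of Kudla's generating series. It follows that $\NT$ is a toric period of the derivative of an Eisenstein series, up to error terms at the finite places (Corollary \ref{co:limit}). There is no archimedean error.

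\medskip
\noindent\textbf{(II) Local indices (Section \ref{sec:local}).} In the second pairing the error terms become trilinear periods on definite groups. Their $\chi$-component vanishes because $L(\frac12,\chi)=0$.

\medskip
\noindent\textbf{(III) Cycles (Sections \ref{sec:cycles} and \ref{sec:proof}).} A limit of Hecke operators isolates the $\chi$-component. The geometric side becomes a linear functional on $\CH(M(\chi))$. The analytic side becomes $L'(\frac12,\chi)$ times a factor which we can make nonzero.

\medskip
Several ideas come from earlier work. The relation between N\'eron--Tate heights of curves and heights of diagonal cycles is due to S.~Zhang \cite{Zh10}. Products of theta one-forms are compared with special cycles, in cohomology, in \cite{BMM}. Discarding bad places as coherent terms is the method of \cite{YZZ,YZZ3}. Expanding one period in two ways is the principle of \cite{Rez}. We treat the archimedean correction as Qiu does in \cite{Qiu}.

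\section{Notations}\label{sec:notations}

We write $\A=\A_F$, and $[R]=R(F)\backslash R(\A)$ for a group $R$ over $F$. We fix an additive character of $\A/F$, and an isomorphism $\overline\Q_\ell\cong\C$.

\subsection{Unitary groups and Weil representations}

\begin{enumerate}[(W1)]
\item Let $\V$ be a totally positive definite incoherent hermitian space of rank $2$ over $\A_E$, and put $H=\U(\V)$. Let $\Sigma$ be the set of finite places where $\V$ is anisotropic. We assume that $\Sigma\neq\emptyset$. For $v\in\Sigma$, let $1-e_v$ be the averaging operator over the compact group $\SU(\V_v)$. Put $e=\prod_{v\in\Sigma}e_v$ and $\sS=\sS(\V_f)$.

\item A skew-hermitian space $W$ and a character $\mu$ with $\mu|_{\A^\times}=\eta^{\dim W}$ give a Weil representation of $\U(W)\times H$. The splitting character attached to $\V$ is trivial. With the conventions of \cite{GI}, the theta lift of $\pi$ has base change $\BC(\pi)\otimes\mu$ if $\dim W=2$. If $\dim W=1$, the lift of a character $\xi$ has base change $\mu\boxplus\mu\check\xi$, where $\check\xi(z)=\xi(z/\bar z)$.

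\item A \emph{theta datum} is a triple $(W_i,\mu_i,\xi_i)$. Here $W_i$ is a skew-hermitian line over $E$, $\mu_i$ is conjugate symplectic, and $\xi_i$ is a character of $[\U(W_i)]$. At each real place $u$ we require that $H(F_u)$ fix the vacuum vector of the Fock model, and that $\U(W_i)(F_u)$ act on it by $\xi_{i,u}$. The first condition says that $k_u(\mu_i)=\pm1$, according to the sign of $W_{i,u}$. Let $\omega_i$ be the finite part of the Weil representation, and $\rho_i$ its $\xi_i$-isotypic quotient.

\item Put $G=\U(1,1)$. We identify $G$ with $\U(W_i\oplus W_i^-)$, using the diagonal as the standard isotropic line. Then $\omega_i\otimes\bar\omega_i=\sS$. Let $g_{i,\infty}\in G(F_\infty)$ carry the Gaussian to a multiple of the product of the two vacuum vectors. For a function $\varphi$ on $[G]$, put
\[
\Lambda_i\varphi=\int_{[\U(W_i)]^2}\varphi((t,t')g_{i,\infty})\,\xi_i(t)^{-1}\xi_i(t')\,dt\,dt'.
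\]

\item We fix two theta data, $i=1,2$, and put
\[
W=W_1\oplus W_2,\quad T=\U(W_1)\times\U(W_2),\quad\xi=\xi_1\boxtimes\xi_2,\quad\nu=\mu_1\mu_2,\quad\omega=\omega_1\otimes\omega_2 .
\]
We assume that $W$ is anisotropic. Regrouping the four factors gives
\begin{equation}\label{eq:regroup}
\sS\otimes\sS=\omega\otimes\bar\omega .
\end{equation}
We write $\Phi_1\otimes\Phi_2$ for pure tensors on the left and $\phi\otimes\bar\phi'$ for those on the right.
\end{enumerate}

\subsection{Eisenstein series}

The group $G^\square=\U(W\oplus W^-)$ contains $G\times G$ and $\U(W)\times\U(W)$, acting on the two sides of \eqref{eq:regroup}. Both are doubling subgroups, the first one after a rational conjugation and the usual involution in the second variable.

Let $\Phi\in\sS\otimes\sS$ be factorizable. A \emph{section for} $\Phi$ is a factorizable holomorphic section of the Siegel degenerate principal series $I(s)$ of $G^\square$ with the following properties. It is standard at infinity and at almost all places, and its value at $s=0$ is the Siegel--Weil section of $\Phi$ tensored with the Gaussian. Its Eisenstein series vanishes at $s=0$ because $\V$ is incoherent. We write $\cE_\Phi$ for the derivative at $s=0$.

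For finite $v$, the space $I_v(0)$ is spanned by the Siegel--Weil sections of the hermitian planes over $E_v$. This has two consequences.
\begin{enumerate}[(E1)]
\item At a split place $v$, the function $\cE_\Phi$ does not depend on the local section. The map $\Phi_v\mapsto\cE_\Phi$ is $G^\square(F_v)$-equivariant and $H(F_v)$-invariant.
\item Changing the section at a nonsplit finite place adds to $\cE_\Phi$ the theta integral of a totally positive definite space, which is holomorphic.
\end{enumerate}

We use the following facts on the doubling method \cite{HKS,GQT}. Let $\pi$ be an infinite-dimensional cuspidal representation of $G$ or of $\U(W)$. The $\pi$-component of the restricted Eisenstein series is
\begin{equation}\label{eq:doubling}
\frac{L(s+\frac12,\pi)}{b(s)}\bigotimes_vZ_v^\natural(s,\pi_v),
\end{equation}
where $b(s)$ is holomorphic and nonzero at $s=0$, and $Z_v^\natural$ is the normalized local zeta integral. All factors are holomorphic at $s=0$.

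We say that $\pi_v$ \emph{occurs} if it is a quotient of the Weil representation attached to $\V_v$. At a nonsplit place, $\pi_v$ occurs for exactly one hermitian plane. If it does not occur for $\V_v$, then $Z_v^\natural(0,\pi_v)$ vanishes on the Siegel--Weil sections of $\V_v$. If it occurs and is tempered, then $Z_v^\natural(0,\pi_v)$ defines a positive definite inner product on its theta lift \cite{HLS,GQT}.

\subsection{Shimura curves and heights}

Let $X=\{X_K\}$ be the tower of Shimura curves over $E$ attached to $\V$. They are proper since $\Sigma\neq\emptyset$. All pairings on $X_K$ are multiplied by $\vol(K)$ and extended $\C$-bilinearly. For $\Phi_1\in\sS$, let $Z(g,\Phi_1)\in\Pic(X)_\C$ be Kudla's generating series. Let $\Omega_u(g,\Phi_1)$ be the Kudla--Millson theta form on the complex curve $X_u$. Both are automorphic in $g\in G(\A)$, and $\Omega_u$ represents the class of $Z$ \cite{KM}, \cite[Theorem 3.5]{Liu1}.

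Let $\widehat D,\widehat D'$ be metrized line bundles of degree zero on every geometric component. Let $m_w,m_w'$ be their curvatures at the places $w$ of $E$. At a finite place these are finitely supported measures on the Berkovich curve. Subtracting the flat metrics gives
\begin{equation}\label{eq:FH}
\widehat D\cdot\widehat D'=\langle D,D'\rangle+\sum_wJ_w(m_w,m_w').
\end{equation}
Here $\langle\,,\rangle$ is the negative of the N\'eron--Tate pairing. Up to the usual local weight, $J_w(m,m')=\int g\,m'$, where $dd^cg=m$. At an archimedean place $J_w$ is continuous for the $L^2$-norm.

The group $\SU(\V_f)$ acts trivially on the geometric components of $X$. Hence a divisor or measure fixed by $e$ has degree zero on every component.

\section{Theta One-forms and Special Divisors}\label{sec:divisors}

For a polarized abelian variety $A$ over $E$, let $\widehat P$ be the Poincar\'e bundle on $A\times A$ with its canonical metrics. Put $\Mor(X,A)=\varinjlim_K\Mor_E(X_K,A)\otimes\C$. The pullback $(f,f')^*\widehat P$ is biadditive, and $f^*\colon h^1(A)\to h(X)$ is additive in $f$. We extend both to $\Mor(X,A)$ by linearity. A bar denotes complex conjugation of the coefficients.

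We recall Liu's description of the Albanese variety of a unitary Shimura variety of rank at least $3$ \cite[Proposition 4.13 and Theorem 4.18]{Liu21}. Its first cohomology is the sum, with multiplicity one, of the Weil representations attached to the theta data, and these are realized by theta one-forms. Those with splitting character $\mu$ are pulled back from a rank one summand $N\subset h^1(A_\mu)$ of a CM abelian variety $A_\mu$ over $E$. One has $N(1)\cong M(\mu^\epsilon)$. Here $\epsilon=\pm1$ is a universal sign which depends only on the conventions for canonical models. Its value will not matter.

\begin{proposition}\label{prop:divisor}
Put $A_i=A_{\mu_i}$, with summand $N_i\subset h^1(A_i)$. There are an $H(\A_f)$-equivariant linear map $f_i\colon\omega_i\to\Mor(X,A_i)$ and a constant $c_i\neq0$ with the following properties.
\begin{enumerate}[(1)]
\item The morphism $f_i(\phi)^*\colon h^1(A_i)\to h(X)$ factors through $N_i$. Its effect on $H^1$ depends only on the image of $\phi$ in $\rho_i$.
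\item Define a linear map $\widehat D_i$ on $\sS=\omega_i\otimes\bar\omega_i$ by $\widehat D_i(\phi\otimes\bar\phi')=(f_i(\phi),\overline{f_i(\phi')})^*\widehat P_i$. Then $\widehat D_i(\Phi_i)$ has class $c_i\Lambda_iZ(\cdot,\Phi_i)$ in $\Pic(X)_\C$. Its curvature at every real place $u$ is $c_i\Lambda_i\Omega_u(\cdot,\Phi_i)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We drop the index $i$. We first work on a threefold, where the identity can be tested in cohomology.

Let $V_0$ be a totally positive definite hermitian plane over $E$. Choose a finite Schwartz function $\phi_0$ for the pair $(W,V_0)$ whose theta function on $[\U(W)]$, formed with the vacuum vectors, is a character $\xi_0$. To obtain one, project a nonzero theta function to a character occurring in it. Let $X^+$ be the Shimura variety of $\V^+=\V\oplus V_0$. A superscript $+$ denotes the objects attached to $\V^+$ and $(W,\mu,\xi\xi_0)$.

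Liu's theorem embeds $\rho^+$ in $\Mor(X^+,A)$ modulo locally constant maps. At a split place, the group acts on locally constant maps through characters of finite order. None of these has the cuspidal support of the local component of $\rho^+$. So the embedding lifts to an equivariant map $f^+\colon\rho^+\to\Mor(X^+,A)$, with values in the eigenspace belonging to $N$.

Let $\alpha_u$ be an invariant one-form on $A_u$ spanning the realization of $N$. By multiplicity one we may scale it so that $f^+(\phi)^*\alpha_u$ is the theta one-form $\theta_u^+(\phi)$. The curvature of $\widehat D^+(\phi\otimes\bar\phi')$ is then a fixed nonzero multiple of $\theta^+_u(\phi)\wedge\overline{\theta^+_u(\phi')}$. In the Fock model, the Kudla--Millson Schwartz form is a nonzero multiple of the wedge product of the Schwartz form defining $\theta_u^+$ and its conjugate \cite{BMM}. Hence the curvature of $\widehat D^+(\Phi)$ is $c_u\Lambda^+\Omega_u^+(\cdot,\Phi)$ for a constant $c_u\neq0$.

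We claim that the span of the classes $D^+(\Phi)$ and of the Fourier coefficients of $Z^+$ injects into $H^2(X_u^+,\C)$. Fix a level and a good split place $v$, with residue cardinality $q$. The span is a sum of quotients of $\sS(\V_f^+)$. By the unramified theta correspondence for $(\mathrm{GL}_2,\mathrm{GL}_4)$, its support as a module over the spherical Hecke algebra at $v$ consists of Satake parameters containing $q^{1/2}$ and $q^{-1/2}$. The kernel of the cycle class map is a quotient of $\Pic^0$ of $X^+$, or of a smooth compactification if $F=\Q$. It is therefore supported on Satake parameters occurring in $H^1$, and these have absolute values $q,1,1,q^{-1}$. The two supports are disjoint, which proves the claim.

It follows that $D^+=c_u\Lambda^+Z^+$ in $\Pic(X^+)_\C$. The class $D^+(\phi\otimes\bar\phi)$ is nonzero whenever $\theta_u^+(\phi)\neq0$, because this one-form is holomorphic or antiholomorphic. So $c_u$ does not depend on $u$.

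Finally put $f(\phi)=f^+(\phi\otimes\phi_0)|_X$. Restriction to $X$ turns $\theta_u^+$, $\Omega_u^+$ and $Z^+$ into the corresponding series for $\V$, multiplied by the theta function of $V_0$. For $Z^+$ this is \cite[Proposition 3.4]{Liu1}. On the tori of integration this theta function is $\xi_0(t)$, respectively $\xi_0(t)\xi_0(t')^{-1}$. Both assertions follow.
\end{proof}

\begin{definition}
We define linear forms on $\sS\otimes\sS$ and on $e\sS\otimes e\sS$, respectively, by
\[
\NT(\Phi_1\otimes\Phi_2)=\widehat D_1(\Phi_1)\cdot\widehat D_2(\Phi_2),\qquad J_w(\Phi_1\otimes\Phi_2)=J_w(m_{1,w},m_{2,w}),
\]
where $m_{i,w}$ is the curvature of $\widehat D_i(\Phi_i)$ at $w$.
\end{definition}

\section{Doubling Zeta Integrals and a Limit Formula}\label{sec:doubling}

\subsection{Recollections on the arithmetic inner product formula}

In this section we restrict $\cE_\Phi$ to $G\times G$. The word ``holomorphic'' refers to the weight of the Gaussian.

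\begin{theorem}[Liu]\label{thm:liu}
There is a constant $\kappa\neq0$ such that the following hold for $\Phi=\Phi_1\otimes\Phi_2$ and the standard section.
\begin{enumerate}[(a)]
\item Let $\tau$ be a cuspidal representation of $G$ generated by a holomorphic form, all of whose local components occur. Then $\cE_\Phi(g_1,g_2)$ and $\kappa\langle Z(g_1,\Phi_1),Z(g_2,\Phi_2)\rangle$ have the same $\tau$-component.
\item Suppose that, at two finite places $v_1,v_2$, the function $\Phi$ is supported on pairs of vectors with nonsingular moment matrix. Let $g_1,g_2$ be trivial at $v_1,v_2$. Then $\cE_\Phi(g_1,g_2)$ is a sum of terms indexed by the nonsplit places of $F$. The term of a finite place is holomorphic. The term of a real place $u$ has $(t_1,t_2)$-th Fourier coefficient equal to $\kappa$ times the star product pairing of Kudla's Green functions for $Z_{t_1}(g_1,\Phi_1)$ and $Z_{t_2}(g_2,\Phi_2)$.
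\end{enumerate}
\end{theorem}

Part (a) is the main theorem of \cite{Liu2}, which holds for arbitrary ramification, combined with \eqref{eq:doubling}. Part (b) is \cite[Section 2 and Theorem 4.20]{Liu1}. It is the archimedean step in the proof of (a), which is why the two constants agree.

\subsection{Choice of sections}

\begin{lemma}\label{lem:section}
Let $\Phi_1,\Phi_2\in e\sS$ be factorizable and let $v$ be a nonsplit finite place. There is a local section for $\Phi_v$ such that $Z_v^\natural(s,\tau_v)$ vanishes to order at least two at $s=0$, for every cuspidal $\tau$ such that $\tau_v$ does not occur. For $v\in\Sigma$ it can be taken supercuspidal in both variables. For almost all $v$ it is the standard section.
\end{lemma}

\begin{proof}
If the data at $v$ are unramified, then only unramified $\tau_v$ contribute, and these occur.

Let $v\in\Sigma$. Since $\V_v$ is anisotropic, the Jacquet module of $\sS(\V_v)$ is given by evaluation at $0$, which vanishes on $e_v\sS(\V_v)$. So $\Phi_{i,v}$ generates a finite sum of supercuspidal representations of $G(F_v)$, all of which occur. Apply the corresponding Bernstein idempotents to the standard section, in both variables. This does not change its value at $s=0$, and it makes $Z_v^\natural(s,\tau_v)$ identically zero for every other $\tau_v$.

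Let $v\notin\Sigma$, and let $\V_v'$ be the anisotropic plane. Choose a compact open $U\subset G(F_v)$ fixing the standard section in both variables. A representation which does not occur is a lift from the compact group $\U(\V_v')$, and so is square integrable. Only finitely many such $\tau_v$ have $\tau_v^U\neq0$. Consider the map $\bigoplus Z_v^\natural(0,\tau_v)$ from the $U\times U$-invariant Siegel--Weil sections of $\V_v'$ to $\bigoplus\End(\tau_v^U)$. It is a map of Hecke bimodules, and it is nonzero on each of the pairwise nonisomorphic simple summands. Hence it is surjective. We can therefore subtract $s$ times a standard section for $\V_v'$ so as to cancel the derivatives of all these zeta integrals.
\end{proof}

From now on we use these sections at the nonsplit places. By (E1), $\cE_\Phi$ is linear in the components of $\Phi$ at the split places.

\subsection{The limit formula}

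\begin{proposition}\label{prop:kernel}
For factorizable $\Phi_1,\Phi_2\in e\sS$ and all $g_1,g_2\in G(\A)$,
\[
\cE_\Phi(g_1,g_2)=\kappa\langle Z(g_1,\Phi_1),Z(g_2,\Phi_2)\rangle+\kappa\sum_{u\mid\infty}J_u\bigl(\Omega_u(g_1,\Phi_1),\Omega_u(g_2,\Phi_2)\bigr).
\]
\end{proposition}

\begin{proof}
Let $\cR_\Phi$ be the difference of the two sides. It is smooth and of uniform moderate growth. It is cuspidal in both variables, being supercuspidal at a place of $\Sigma$. So it suffices to show that it is orthogonal to $\tau\boxtimes\tau'$ for all cuspidal $\tau,\tau'$.

\emph{Case 1: some finite component $\tau_v$ does not occur.} The right side has no $\tau$-component, because $Z$ and $\Omega_u$ are $G(F_v)$-equivariant in $\Phi_1$. The left side has none by \eqref{eq:doubling} and Lemma \ref{lem:section}.

\emph{Case 2: all finite components occur and $\tau$ contains a holomorphic form.} The root number of $\tau$ is $-1$ since $\V$ is incoherent. So the $\tau$-component of $\cE_\Phi$ does not depend on the section. The $\tau$-component of $\Omega_u$ is a harmonic two-form, as the theta correspondence matches the Casimir operators. It has integral zero on every component of $X_u$, so it vanishes. Now apply Theorem \ref{thm:liu}(a).

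\emph{Case 3: $\tau$ contains no holomorphic form.} Suppose first that $\Phi$ has nonsingular support at two split places $v_1,v_2$. The Fourier coefficients of $\Omega_u$ are the curvatures of Kudla's Green functions. The star product pairing minus $J_u$ of these curvatures is the local N\'eron pairing of the two divisors of degree zero. This pairing depends holomorphically on $g_1,g_2$. By Theorem \ref{thm:liu}(b) and (E2), $\cR_\Phi$ is holomorphic when $g_1,g_2$ are trivial at $v_1,v_2$. By weak approximation it is holomorphic everywhere, so it has no $\tau$-component.

In general, choose split places $v_1,v_2$ at which $\tau$ is tempered. They exist by \cite{Ram1}, since $\tau$ comes from a cusp form on $\mathrm{GL}_2$ over $F$. By (E1), the pairing of $\cR_\Phi$ with $\tau\boxtimes\tau'$ is invariant under $G\times G\times H$ at $v_1$ and $v_2$. At each of these places the space of such invariant functionals has dimension at most one. A nonzero one is nonzero on some $\Phi_{v_j}$ with nonsingular support \cite[Propositions 3.6 and 3.13]{LL1}. So the pairing vanishes for all $\Phi$.
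\end{proof}

\begin{corollary}\label{co:limit}
For $\Phi\in e\sS\otimes e\sS$, factorizable at the nonsplit places,
\[
\NT(\Phi)=\frac{c_1c_2}{\kappa}\,(\Lambda_1\otimes\Lambda_2)\,\cE_\Phi+\sum_{w\nmid\infty}J_w(\Phi).
\]
\end{corollary}

\begin{proof}
Apply $\Lambda_1\otimes\Lambda_2$ to Proposition \ref{prop:kernel}, and compare with \eqref{eq:FH} using Proposition \ref{prop:divisor}(2).
\end{proof}

\section{Local Indices}\label{sec:local}

In this section and the next we make the following assumption.

\begin{assumption}\label{asp}
We are given conjugate symplectic characters $\chi,\chi'$ with $L(\frac12,\chi)=0$ and $\{k_u(\nu\chi),k_u(\nu\chi')\}=\{1,-1\}$ for all real $u$.
\end{assumption}

Fix a factorizable $\Phi\in e\sS\otimes e\sS$ and write it as a finite sum $\sum_j\phi_j\otimes\bar\phi_j'$ by \eqref{eq:regroup}. We take each $\phi_j,\phi_j'$ to be a pure tensor in $\omega_1\otimes\omega_2$ whose factors are fixed by a small level $K$. We take $K_v$ normal in $H(F_v)$ for $v\in\Sigma$. Let $S$ be a finite set of places outside which all the data are unramified.

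Let $\T$ be the spherical Hecke algebra of $H$ at the split places outside $S$. It acts diagonally on $\omega=\omega_1\otimes\omega_2$. Let $\fs\colon\T\to\C$ be the character attached to $\nu\chi\boxplus\nu\chi'$. Hecke eigenvalues at almost all split places determine the base change of an automorphic representation \cite{Ram2}. For $t,t'\in\T$ put
\[
\Phi(t,t')=\sum_jt\phi_j\otimes\overline{t'\phi_j'}.
\]
This differs from $\Phi$ only at split places. In particular it lies in $e\sS\otimes e\sS$.

\subsection{Recollections on bad reduction}

Let $w$ be a finite place of $E$ above $v$, and let $X^\an$ be the Berkovich curve over $\C_w$. We fix $K_v$ and let $K^v$ vary. The geometric components of $X$ are quaternionic Shimura curves. We use the following facts from \cite{Car1,Car2,BZ}; see \cite{Liu2} for the unitary formulation.

There is a totally definite inner form $H'$ of $\U(2)$ over $F$, isomorphic to $H$ at the finite places other than $v$. The supersingular locus is an open subspace with a Hecke-equivariant uniformization
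\[
X_K^\sing=H'(F)\backslash\bigl(\cM\times H(\A_f^v)/K^v\bigr).
\]
\begin{enumerate}[(R1)]
\item Let $v\notin\Sigma$. Then $H'(F_v)$ is compact modulo its center, and $\cM$ is a Lubin--Tate space, whose components are wide open curves. The complement of $X_K^\sing$ consists of open discs and finitely many points of type 2, which we call the \emph{ordinary vertices}. The group $\SU(\V_f^v)$ acts trivially on the ordinary vertices. If $v\notin S$ and $K_v$ is hyperspecial, then $X_K$ has good reduction, and no other point has positive genus.
\item Let $v\in\Sigma$. Then $X^\sing=X^\an$, and $\cM$ is a Drinfeld space. The group $\SU(\V_v)$ acts trivially on $\pi_0(\cM)$. It also acts trivially on the first homology of the skeleton of $X_K^\an$, since by local--global compatibility only characters of $H(F_v)$ contribute to the monodromy.
\end{enumerate}

The abelian varieties $A_i$ have good reduction $\bar A_i$ over $\C_w$. Let $x$ be a point of type 2 with residue curve $C_x$. An element $f\in\Mor(X,A_i)$ induces
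\[
f_x\in\Hom(\Jac C_x,\bar A_i)\otimes\C .
\]
The mass at $x$ of the curvature of $(f,f')^*\widehat P_i$ is the degree of its reduction on $C_x$. This is a bilinear function of $(f_x,f_x')$.

For $x\in\cM$ and $h\in H'(\A_f)$, the uniformization identifies $C_x$ with the residue curve of the point $[h_vx,h^v]$. A linear form $\lambda$ on $\Hom(\Jac C_x,\bar A_i)\otimes\C$ thus gives a map
\begin{equation}\label{eq:a}
\phi\longmapsto a(\phi),\qquad a(\phi)(h)=\lambda\bigl(f_i(\phi)_{[h_vx,h^v]}\bigr),
\end{equation}
from $\omega_i^{K_v}$ to automorphic forms on $H'$. It is $H(\A_f^v)$-equivariant and factors through $\rho_i$. We call it a \emph{coefficient of type $i$}.

\begin{lemma}\label{lem:trilinear}
Let $a_1,a_2$ be coefficients of types $1$ and $2$.
\begin{enumerate}[(1)]
\item If $v$ splits in $E$, then $a_1=a_2=0$.
\item Every product $a_1(\phi_1)a_2(\phi_2)$ is orthogonal to every automorphic representation $\sigma$ of $H'$ with base change $\nu\chi\boxplus\nu\chi'$.
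\end{enumerate}
\end{lemma}

\begin{proof}
The form $a_i(\phi_i)$ lies in a sum of representations with base change $\mu_i\boxplus\mu_i\check\xi_i$. The group $H'$ is the kernel of the similitude character on $(B^\times\times E^\times)/F^\times$, for a definite quaternion algebra $B$. Its automorphic representations are restrictions of representations $\tau\boxtimes\lambda$, and their base changes are twists of $\tau_E$. In our situation $\tau_E$ is a sum of two unitary characters. So $\tau$ is the Jacquet--Langlands transfer of a representation induced from $E$.

If $v$ splits, then $B_v$ is a division algebra while the induced representation is a principal series at $v$. This is impossible, which proves (1).

For (2), let $\tau_i\boxtimes\lambda_i$, for $i=1,2,3$, correspond to the two factors and to $\bar\sigma$. The period vanishes unless $\lambda_1\lambda_2\lambda_3$ factors through the norm. In that case we twist the third representation by a character of the similitude so that $\lambda_1\lambda_2\lambda_3=1$. The period over $[H']$ is then a combination of the trilinear periods on $B^\times$ of $(\tau_1,\tau_2,\tau_3)$ and of $(\tau_1,\tau_2,\tau_3\otimes\eta)$. Since $\tau_3\otimes\eta\cong\tau_3$, the square of $L(s,\tau_1\times\tau_2\times\tau_3)$ is the tensor product $L$-function of the three base changes. This is a product of eight Hecke $L$-functions, one of which is $L(s,\mu_1\mu_2(\nu\chi)^{-1})=L(s,\chi)$. Hence $L(\frac12,\tau_1\times\tau_2\times\tau_3)=0$, and the periods vanish by the theorem of Harris and Kudla \cite{HK}.
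\end{proof}

\subsection{Locality of the error terms}

\begin{lemma}\label{lem:kernel}
Let $v$ be nonsplit. There is an $H'(F_v)$-invariant kernel $k(x,y)$ on the vertices of the skeleton $\Gamma$ of $\cM$, supported on finitely many orbits of pairs, with the following property. For all small $K^v$ and all measures $m,m'$ on the vertices of $X_K^\an$ which are fixed by $e$, the number $J_w(m,m')$ is a fixed multiple of
\[
\vol(K)\sum_{(x,y,h)}k(x,y)\,m([x,h])\,m'([y,h]).
\]
Here $h\in H(\A_f^v)/K^v$, and the triples are taken modulo $H'(F)$.
\end{lemma}

\begin{proof}
We may choose the potential $g$ of $m$ to be fixed by $e$.

Suppose that $v\notin\Sigma$. By (R1), $g$ and $m'$ vanish at the ordinary vertices. So on each component of $X^\sing_K$, the function $g$ solves a Dirichlet problem on a finite graph. We take for $k$ the Dirichlet Green function on $\Gamma$.

Suppose that $v\in\Sigma$, and consider finite chains on $\Gamma$. By (R2), $e_vH_0(\Gamma)=0$. Every finite subgraph of $\Gamma$ embeds in the skeleton of $X_K^\an$ for small enough $K^v$. So (R2) also gives $e_vH_1(\Gamma)=0$. Hence $\partial\colon e_vC_1(\Gamma)\to e_vC_0(\Gamma)$ is bijective. Let $k(x,y)$ be the inner product of the finite chains $\partial^{-1}e_v[x]$ and $\partial^{-1}e_v[y]$, weighted by the edge lengths. It is supported on finitely many orbits, because $\Gamma$ is locally finite and $H'(F_v)$ acts cocompactly. The images of the chains $\partial^{-1}e_v[x]$, weighted by $m$, add up to a flow on the global skeleton with boundary $m$. By (R2), only one such flow is fixed by $e_v$, so it is the gradient of $g$. Since $J_w$ is, up to sign, the inner product of the two gradients, the formula follows.
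\end{proof}

For $f\in\Mor(X,A_i)$, put $\widehat P_i(f)=(f\times\mathrm{id})^*\widehat P_i$, a metrized line bundle on $X\times A_i$. For $\phi=\phi_1\otimes\phi_2\in\omega$, put
\[
\widehat\beta(\phi)=\widehat P_1(f_1(\phi_1))\cdot\widehat P_2(f_2(\phi_2))\quad\text{on }X\times A_1\times A_2,
\]
and extend linearly. The reduction of $\widehat\beta(\phi)$ on $C_x\times\bar A_1\times\bar A_2$ has K\"unneth type $(2,1,1)$. So it is numerically equivalent to $[\mathrm{pt}]\times n_x(\phi)$ for a class $n_x(\phi)\in\NS(\bar A_1\times\bar A_2)_\C$. This class is bilinear in $(f_1(\phi_1)_x,f_2(\phi_2)_x)$.

\begin{proposition}\label{prop:local}
There is $t_0\in\T$ with $\fs(t_0)=1$ such that:
\begin{enumerate}[(1)]
\item $t_0$ acts on $H^*(X_K)$ as the projector onto the $\fs$-eigenspace, which lies in $H^1$;
\item $J_w(\Phi(tt_0,t_0))=0$ for all $t\in\T$ and all finite $w$;
\item $n_x(t_0\phi_j')=0$ for all $j$, all finite $w$ and all points $x$ of type 2.
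\end{enumerate}
\end{proposition}

\begin{proof}
We take $t_0$ to be a product of finitely many elements on which $\fs$ is $1$. One factor gives (1), since $\T$ acts semisimply on cohomology.

Choose two split places $v_1,v_2\notin S$. At $v_l$, with residue cardinality $q$, take the operator with Satake transform $(1-qa/b)(1-qb/a)$, where $a,b$ are the Satake parameters. It kills every module on which $\SU(\V_{v_l})$ acts trivially. It is not in $\ker\fs$, as $\nu\chi$ and $\nu\chi'$ are unitary. We include multiples of both operators as factors. For any $v$, one of the $v_l$ differs from $v$. By (R1), this gives (3) at all ordinary vertices.

Suppose that $v$ is split, or that $v\notin S$. In the split case the factors of $tt_0\phi_j$ may be ramified at $v$, but Lemma \ref{lem:trilinear}(1) holds at every level. By that lemma or by good reduction, $f_i(\cdot)_x=0$ unless $x$ is an ordinary vertex. This proves (3) at $w$. It also shows that the curvature of $\widehat D_1(\Phi_1)$ is invariant under $\SU(\V_{v'})$ for $v'\in\Sigma$. So this curvature is zero for $\Phi_1\in e\sS$, which proves (2) at $w$.

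There remain finitely many nonsplit $v\in S$. Expand the masses in Lemma \ref{lem:kernel} in bases of the spaces $\Hom(\Jac C_x,\bar A_i)\otimes\C$, and regroup as in \eqref{eq:regroup}. Then $J_w$ becomes the restriction to $e\sS\otimes e\sS$ of a finite sum of forms
\[
\phi\otimes\bar\phi'\longmapsto\int_{[H']}r(\phi)\,\overline{r'(\phi')},
\]
where $r(\phi_1\otimes\phi_2)=a_1(\phi_1)a_2(\phi_2)$ for coefficients $a_1,a_2$, and likewise for $r'$. This expression does not depend on $K^v$. The coordinates of $n_x(\phi)$ at the supersingular points are also given by finitely many maps of the same form as $r$.

Each such map is $\T$-equivariant on $K$-invariant vectors. By Lemma \ref{lem:trilinear}(2), the forms $r(\phi_j)$ and $r(\phi_j')$ generate a finite-dimensional semisimple $\T$-module in which $\fs$ does not occur. We include a last factor which kills all these modules.
\end{proof}

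\section{Cycles of Codimension Two}\label{sec:cycles}

For $\phi=\phi_1\otimes\phi_2\in\omega$, the cup product of $f_1(\phi_1)^*$ and $f_2(\phi_2)^*$ is a morphism of Chow motives
\[
z(\phi)\colon N_1\otimes N_2\longrightarrow h(X).
\]
The map $z$ extends linearly and equivariantly to $\omega$. We regard $z(\phi)$ as the class of a one-cycle on $X\times A_1\times A_2$.

\begin{lemma}\label{lem:motive}
For $\phi\in\omega^K$, the class $z(t_0\phi)$ and the generic fiber of $\widehat\beta(t_0\phi)$ belong to the Chow groups of direct sums of copies of $M(\chi^\epsilon)$ and $M(\chi'^\epsilon)$. Moreover $z(tt_0\phi)=\fs(t)z(t_0\phi)$ for $t\in\T$.
\end{lemma}

\begin{proof}
The Hodge class splits $h(X_K)$ as $h^0\oplus h^1\oplus h^2$, compatibly with Hecke correspondences. An endomorphism of one of these summands is determined by its action on cohomology. So $t_0$ projects onto a summand $h^1(X_K)[\fs]$, on which $\T$ acts through $\fs$.

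By \cite[Theorem D.6]{Liu21}, the Galois representation of this summand is a sum of copies of the characters attached to the two constituents $\nu\chi$ and $\nu\chi'$. By Faltings' isogeny theorem, $h^1(X_K)[\fs](1)$ is a sum of copies of $M((\nu\chi)^\epsilon)$ and $M((\nu\chi')^\epsilon)$. Now $z(t_0\phi)$ lies in the Chow group of
\[
N_1^\vee\otimes N_2^\vee\otimes h^1(X_K)[\fs].
\]
This is a sum of rank one CM motives with characters $\chi^\epsilon$ and $\chi'^\epsilon$, so Remark \ref{rem:unique} applies. The class $\beta(\phi)$ corresponds to $z(\phi)$ under the isomorphisms $h^1(A_i)^\vee\cong h^1(A_i)(1)$ given by the Poincar\'e bundles.
\end{proof}

Let $\delta_1,\delta_2,\dots$ generate $\ker\fs$ and have $L^1$-norm at most $1$. For $k\geq1$ put
\[
t_k=\prod_{l\leq k}(1-\delta_l^*\delta_l)^k .
\]
Then $\fs(t_k)=1$. By the spectral theorem, on the spherical vectors of any unitary representation, $t_k$ converges strongly to the orthogonal projection onto the $\fs$-eigenspace.

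\begin{proposition}\label{prop:height}
For each $j$ there are a level $K'$ and a linear form $h_j$ on $\CH_1(Y_{\overline\Q})_\C$, where $Y=X_{K'}\times A_1\times A_2$, such that
\[
\lim_{k\to\infty}\NT\bigl(t_kt_0\phi_j\otimes\overline{t_0\phi_j'}\bigr)=h_j(z(t_0\phi_j)).
\]
If $\chi$ has Hodge level $3$ and $\CH(M(\chi'^{\pm1}))=0$, then $h_j$ vanishes on algebraically trivial classes.
\end{proposition}

\begin{proof}
Let $\widehat\beta$ be the complex conjugate of $\widehat\beta(t_0\phi_j')$. It is a combination of products of two metrized line bundles on $Y$, for small enough $K'$. After a finite extension of $E$, these come from the product of a regular semistable model of $X_{K'}$ with the abelian schemes extending the $A_i$. By Proposition \ref{prop:local}(3), $\widehat\beta$ has degree zero on every vertical surface of this model.

Let $\alpha_{i,u}$ be an invariant one-form spanning the realization of $N_i$ at $u$. Define a two-form on $X_u$, linear in $\omega$, by
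\[
\vartheta_u(\phi_1\otimes\phi_2)=f_1(\phi_1)^*\alpha_{1,u}\wedge f_2(\phi_2)^*\alpha_{2,u}.
\]
The curvature of $\widehat\beta$ at $u$ is a constant multiple of $\overline{\vartheta_u(t_0\phi_j')}\wedge\alpha_{1,u}\wedge\alpha_{2,u}$. The first factor is exact by Proposition \ref{prop:local}(1). So the curvature is $dd^c\gamma_u$, where $\gamma_u=g_u\,\alpha_{1,u}\wedge\alpha_{2,u}$ for a smooth function $g_u$ on $X_u$. If the two forms $\alpha_{i,u}$ have the same Hodge type, then $\vartheta_u=0$ and we take $\gamma_u=0$.

Let $h_j$ be the height with respect to $\widehat\beta$ corrected by the $\gamma_u$. With the usual normalizations,
\[
h_j(C)=(\widehat\beta\mid C)-\sum_u\int_{C_u}\gamma_u .
\]
The corrected class has zero curvature and degree zero on vertical surfaces. Hence $h_j(C)$ depends only on the rational equivalence class of $C$ on the generic fiber \cite[\S2.3]{BGS}.

The class $z(\phi)$ is represented by a combination $C(\phi)$ of graphs of maps to $A_1\times A_2$, to which the projectors onto $h^1(A_i)$ have been applied. These projectors are rational combinations of the maps $[n]$, and they fix $\widehat\beta$ and $\gamma_u$. By the projection formula,
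\[
h_j(z(\phi))=\NT\bigl(\phi\otimes\overline{t_0\phi_j'}\bigr)-\sum_u\int_{X_u}g_u\,\vartheta_u(\phi)\qquad(\phi\in\omega^K).
\]
Take $\phi=t_kt_0\phi_j$. The left side does not depend on $k$, by Lemma \ref{lem:motive}. The forms $\vartheta_u(\phi)=t_k\vartheta_u(t_0\phi_j)$ converge in $L^2$ to an $\fs$-eigenform. By Assumption \ref{asp}, an automorphic representation with eigenvalues $\fs$ is a discrete series at $u$. It therefore contributes no function, and no two-form, on $X_u$. So the limit form is zero, and the first assertion follows.

For the second, let $B$ be a smooth projective curve over $\overline\Q$, and let $\Delta\subset B\times Y$ be an integral surface dominating $B$. The function $b\mapsto h_j(\Delta_b)$ is a height function for the class $\Delta^*\beta\in\Pic(B)_\C$, up to a bounded function. To see this, apply the Deligne pairing to $\Delta\to B$.

By Lemma \ref{lem:motive} and the hypothesis on $\chi'$, the class $\beta$ lies in a sum of copies of $\CH(M(\chi^{-\epsilon}))$. As $\chi$ has Hodge level $3$, one of the Hodge--Tate weights of $M(\chi^{-\epsilon})$ does not occur in $H^1(B)(1)$. So $\Delta^*$ induces zero on its realization. Thus $\Delta^*\beta$ has degree zero and trivial Kummer class, and it vanishes by the Mordell--Weil theorem.

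Consequently $h_j(\Delta_b)$ is bounded. Every class in $\Pic^0(B)$ is a difference of effective divisors of bounded degree. So $D\mapsto h_j(\Delta_*D)$ is a bounded homomorphism from $\Pic^0(B)$ to $\C$, and it is zero.
\end{proof}

\section{The Nonvanishing Theorem}\label{sec:proof}

Let $\chi$ be as in Theorem \ref{thm:main}. We now choose the data of Section \ref{sec:notations}.

\subsection{Preparation}

\begin{lemma}\label{lem:aux}
Prescribe local conjugate symplectic characters at a finite set $R$ of nonsplit places containing the real places. There is a conjugate symplectic Hecke character $\chi'$ with these components and with $L(\frac12,\chi')\neq0$.
\end{lemma}

\begin{proof}
Fix a conjugate symplectic $\chi_0$, and write the prescribed characters as $\chi_{0,v}^{-1}\check\zeta_v$ for characters $\zeta_v$ of $\U(1)$. Consider the Weil representation of $\U(1)\times\U(1)$ with splitting character $\chi_0$. By dichotomy and weak approximation, we can choose the two global lines so that $\zeta_v$ occurs for every $v\in R$. Choose $\zeta_v$-eigenvectors for $v\in R$, and let $\phi_R$ be their product.

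Pick $x\in F$ with $\phi_R(x)\neq0$. Away from $R$, take the characteristic function of a small neighborhood of $x$. The resulting theta function on $[\U(1)]$ is nonzero at the identity. So some character $\zeta$ occurs in it, and $\zeta$ has the prescribed components. The Rallis inner product formula for $\U(1)$ \cite{Yang} gives $L(\frac12,\chi_0^{-1}\check\zeta)\neq0$.
\end{proof}

We make the following choices, in this order.
\begin{itemize}
\item \emph{Infinity types.} Put $k_u=k_u(\chi)$. If $|k_u|=3$, put $k_u(\mu_1)=k_u(\mu_2)=-k_u/3$ and $k_u(\chi')=k_u/3$. If $|k_u|=1$, put $k_u(\mu_1)=1$, $k_u(\mu_2)=-1$ and $k_u(\chi')=-k_u$. Choose conjugate symplectic $\mu_1,\mu_2$ of these types. They determine the signs of $W_1,W_2$ at infinity.

\item \emph{The space $W$.} Choose $W$ with the resulting signatures, anisotropic at exactly the finite places in a set $\Sigma'$. Here $\Sigma'$ consists of one or two inert places where $\chi$ is unramified, as parity requires. By weak approximation, write $W=W_1\oplus W_2$ with the required signs. Let $v_0\notin\Sigma'$ be one more inert place where $\chi$ is unramified.

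\item \emph{The character $\chi'$.} By Lemma \ref{lem:aux}, choose $\chi'$ of the above type with $L(\frac12,\chi')\neq0$. We require that at each place of $\Sigma'\cup\{v_0\}$ it have conductor exponent one and order greater than two. Assumption \ref{asp} holds.

\item \emph{A representation of $\U(W)$.} For real $u$, let $\pi_u^\circ$ be the theta lift of the trivial representation of the positive definite group $\U(2)$. It is generated by the image of the vacuum vector, and its parameter is $\chi_u\oplus\chi_u'$ \cite{Pau}. Choose an automorphic representation $\pi^\circ$ of $\U(W)$ with base change $\chi\boxplus\chi'$ and these archimedean components. The multiplicity formula \cite{LLa,Rog} imposes one sign condition. It can be met at $v_0$, where the packet has two members.

\item \emph{The space $\V$.} Let $\V_v$ be the hermitian plane for which $\pi_v^\circ$ occurs. It is positive definite at infinity. By epsilon dichotomy \cite{HKS,GI,Pau}, $\V$ is incoherent, because $\chi$ and $\chi'$ have root numbers $-1$ and $1$.
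\end{itemize}

At a place of $\Sigma'\cup\{v_0\}$ the conductor exponents of $\chi$ and $\chi'$ have different parities. So the product of their local root numbers is $-1$, and exactly one of $\V_v$ and $W_v$ is anisotropic. Therefore $v_0\in\Sigma$, and $W_v$ is split for every $v\in\Sigma$.

\begin{lemma}\label{lem:rankzero}
We have $\CH(M(\chi'^{\pm1}))=0$.
\end{lemma}

\begin{proof}
The character $\chi'$ has Hodge level one. Its automorphic induction is a Hilbert newform of parallel weight two and trivial central character. This form is supercuspidal at $v_0$, so its abelian variety $A$ is parametrized by a Shimura curve. Its central $L$-value is nonzero. By the Gross--Zagier--Kolyvagin theorem over totally real fields \cite{Zh01,Nek1,Nek2,YZZ}, $A(F)$ is finite. The Weil restriction of $A_{\chi'}$ to $F$ is isogenous to a power of $A$, and $\CH(M(\chi'^{\pm1}))$ is a subspace of $A_{\chi'}(E)\otimes\C$.
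\end{proof}

It remains to choose $\xi$ and $\Phi$. Let $\cP$ be the period over $[T]$ against $\xi^{-1}$. Let $\pi$ run over the automorphic representations of $\U(W)$ with base change $\chi\boxplus\chi'$ all of whose components occur. They are tempered. Let $p_\pi\colon\omega\to\pi\otimes\theta(\pi_f)$ be the Howe quotient map, with the vacuum vector inserted at infinity. Put
\[
\cZ(\phi\otimes\bar\phi')=\sum_\pi\bigl((\cP\otimes1)p_\pi\phi,\;(\cP\otimes1)p_\pi\phi'\bigr),
\]
using the inner product on $\theta(\pi_f)$ defined by $\bigotimes_vZ_v^\natural(0,\pi_v)$. For given $\phi,\phi'$ the sum is finite. The hermitian form $\cZ$ on $\omega$ is positive semidefinite and $H(\A_f)$-invariant, and it factors through $\rho_1\otimes\rho_2$.

\begin{lemma}\label{lem:test}
One can choose $\xi$ and a factorizable $\Phi\in e\sS\otimes e\sS$ with $\cZ(\Phi)\neq0$.
\end{lemma}

\begin{proof}
Let $R$ be the sum of the dimensions of the representations $\bigotimes_{v\in\Sigma}\theta(\pi_v)$, where the $\pi_v$ run over the local packets of $\chi_v\oplus\chi_v'$. It is finite since $H(F_v)$ is compact for $v\in\Sigma$, and it does not depend on $\xi$. Fix $d>|\Sigma|R$.

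Let $v\in\Sigma$. The group $\SU(\V_v)$ is the norm one group of a quaternion division algebra. It has finitely many irreducible representations of dimension less than $d$. Each occurs in $\rho_{1,v}$ for only finitely many $\xi_{1,v}$, because the restriction of $\rho_{1,v}$ lies in the dihedral packet attached to $\xi_{1,v}$ \cite{LLa}.

On the other hand, $\pi_v^\circ$ is infinite-dimensional because $W_v$ is split. The compact torus $T(F_v)$ acts on it with multiplicities at most one, and with $\xi_{1,v}\xi_{2,v}$ fixed. So we can choose a character $\xi_v$ occurring in $\pi_v^\circ$ such that every irreducible $\SU(\V_v)$-constituent of $\rho_{1,v}$ has dimension at least $d$.

Choose a nonzero form in $\pi^\circ$ which is a $\xi_v$-eigenvector at $v\in\Sigma$ and is the image of the vacuum at infinity. By weak approximation, a translate of it away from these places is nonzero at the identity. Its restriction to $[T]$ contains a character $\xi$ with the chosen components. This completes the two theta data, and $\cZ\neq0$ by positivity.

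Fix a factorizable vector away from $\Sigma$ for which $\cZ$ induces a nonzero form on $\bigotimes_{v\in\Sigma}(\rho_{1,v}\otimes\rho_{2,v})$. Regard this form as a positive semidefinite operator $Q$. By multiplicity one for $T(F_v)$, its rank is at most $R$.

Let $Q_v$ be the average of $Q$ under conjugation by $\SU(\V_v)$, acting on $\rho_{1,v}$ only. Every eigenvalue of $Q_v$ has multiplicity at least $d$, and $\tr Q_v=\tr Q$. For the Hilbert--Schmidt norm we obtain
\[
\|Q_v\|^2\leq\frac{(\tr Q)^2}{d}\leq\frac Rd\,\|Q\|^2 .
\]
The maps $Q\mapsto Q_v$ are the commuting orthogonal projections $1-e_v$, acting on $\rho_{1,v}\otimes\bar\rho_{1,v}$. Since $\sum_v\|Q_v\|^2<\|Q\|^2$, we have $eQ\neq0$. Thus $\cZ$ is nonzero on $e\sS\otimes\sS$. By $H(\A_f)$-invariance it is nonzero on $e\sS\otimes e\sS$, and hence on a factorizable element of this space.
\end{proof}

\subsection{Proof of the main results}

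\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $\xi$ and $\Phi$ from Lemma \ref{lem:test}, and $t_0$ from Proposition \ref{prop:local}. Put $\Phi^k=\Phi(t_kt_0,t_0)$. By Corollary \ref{co:limit} and Proposition \ref{prop:local}(2),
\begin{equation}\label{eq:k}
\NT(\Phi^k)=\frac{c_1c_2}{\kappa}\,(\Lambda_1\otimes\Lambda_2)\,\cE_{\Phi^k}.
\end{equation}

We now use the second doubling subgroup. Let $\mathcal F$ be the restriction to $[\U(W)]^2$ of the right translate of $\cE_\Phi$ by $(g_{1,\infty},g_{2,\infty})$. It is a smooth function on a compact space, and $(\Lambda_1\otimes\Lambda_2)\cE_\Phi=(\cP\otimes\overline\cP)\mathcal F$.

The unramified theta correspondence identifies $\T$ with the Hecke algebra of $\U(W)$ at the same places. Under this identification $\fs$ is the character attached to $\chi\boxplus\chi'$. By (E1), replacing $\Phi$ by $\Phi^k$ amounts to applying $t_kt_0$ to the first variable of $\mathcal F$ and $\bar t_0$ to the second. These operators commute with the Lie algebra. So as $k\to\infty$ the resulting functions converge in every Sobolev norm, hence uniformly, to the $\fs$-component of $\mathcal F$.

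Every $\pi$ in this component has $L(s,\pi)=L(s,\chi)L(s,\chi')$, which vanishes at $s=\frac12$. So the derivative of \eqref{eq:doubling} involves the local zeta integrals only through their values at $s=0$. In particular, it does not depend on the sections chosen in Lemma \ref{lem:section}. Passing to the limit in \eqref{eq:k} and using Proposition \ref{prop:height}, we get
\begin{equation}\label{eq:final}
\sum_jh_j(z(t_0\phi_j))=\frac{c_1c_2}{\kappa\,b(0)}\;L'(\tfrac12,\chi)\,L(\tfrac12,\chi')\,\cZ(\Phi).
\end{equation}

The right side is nonzero, so $h_j(z(t_0\phi_j))\neq0$ for some $j$. By Lemmas \ref{lem:motive} and \ref{lem:rankzero}, the class $z(t_0\phi_j)$ lies in a sum of copies of $\CH(M(\chi^\epsilon))$. This group is therefore nonzero. If $\chi$ has Hodge level $3$, then $z(t_0\phi_j)$ is not algebraically trivial, by Proposition \ref{prop:height}. The same then holds for one of its components. Finally $\chi^{-1}=\bar\chi$, so complex conjugation of the coefficients exchanges $M(\chi)$ and $M(\chi^{-1})$. Both assertions thus hold for $M(\chi)$, whatever the value of $\epsilon$.
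\end{proof}

\begin{proof}[Proof of Corollary \ref{co:bloch}]
Let $E$ be the CM field of $C$, and let $\chi$ be the unitary normalization of $\psi^3$. Since $C$ is defined over $\Q$, the character $\chi$ is conjugate self-dual. Its infinity type is odd, so it is conjugate symplectic, of Hodge level $3$.

The sum $M(\chi)\oplus M(\bar\chi)$ comes from a summand of $h^3(C^3)(2)$ over $\Q$ with rational coefficients, on which $E$ acts after base change to $E$. Its $E$-rational classes, taken modulo algebraic equivalence over $\overline\Q$, form an $E$-vector space with a semilinear action of $\mathrm{Gal}(E/\Q)$. This space is nonzero by Theorem \ref{thm:main}(2). By Hilbert's Theorem 90 it has a nonzero invariant vector. Taking the trace and clearing denominators gives the required cycle.
\end{proof}

\begin{proof}[Proof of Corollary \ref{co:fermat}]
The characters of $\mu_m^5$ split $h^3(Y_E)(2)$ into motives of rank one. They are CM motives by the inductive structure of Fermat varieties \cite{SK}. Since $Y$ is defined over $\Q$, complex conjugation on $E$ exchanges the eigenlines of $a$ and $a^{-1}$. Poincar\'e duality pairs the same two lines. So each $\chi_a$ is conjugate self-dual of odd infinity type, hence conjugate symplectic. Its Hodge level is at most $3$, and Theorem \ref{thm:main}(1) applies to each summand whose $L$-function has a simple central zero.
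\end{proof}

\end{document}
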